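\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
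\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\boldsymbol{\Lambda}}

\begin{document}

\title[Global Smooth Relativistic Flows]{Global Smooth Relativistic Fluid Flows of Finite Energy in Minkowski Spacetime for $p = K\rho$ With $1/5 < K < 1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article concerns global smooth solutions of finite energy to the relativistic Euler equations in $1+3$ dimensional Minkowski spacetime, under the equation of state $p = K\rho$. We prove that if $1/5 < K < 1$, then a fluid that initially moves close to the speed of light along an expanding family of light rays remains smooth for all future times. No symmetry is assumed, and vorticity and vacuum are allowed. By using the Robinson congruence, we obtain open sets of data with positive density and finite energy whose solutions are smooth on all of $\R^{1+3}$. Every smooth positive function occurs as the initial energy density of a solution that is smooth on all of $\R^{1+3}$. Along each flow line, the Lorentz factor grows like $t^{2K/(1-K)}$. We also show that the value $1/5$ is sharp for our existence theorem: if $K \leq 1/5$, then every compactly supported regular solution without an initial stagnation point breaks down in finite time. In this range we find the order of magnitude of the lifespan, or of its logarithm when $K = 1/5$.
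\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Summary of Main Results}\label{S:INTRO}

We ask whether a finite amount of relativistic fluid with a constant speed of sound can move in flat spacetime forever without forming a singularity. Let $m$ be the Minkowski metric on $\R^{1+3}$ and let $\nabla$ be its connection. The \emph{relativistic Euler equations} are
\begin{equation}\label{E:EULER}
\nabla_\mu T^{\mu\nu} = 0, \qquad T^{\mu\nu} = (\rho + p)u^\mu u^\nu + p\, m^{\mu\nu}, \qquad m(u,u) = -1,
\end{equation}
where $\rho$ is the proper energy density and $u$ is the future-directed four-velocity. We close the system with the \emph{linear equation of state}
\begin{equation}\label{E:EOS}
p = K\rho, \qquad 0 < K < 1.
\end{equation}
The speed of sound is $\sqrt K$, and the total energy is $E = \int T^{00}\,d^3x$.

It is convenient to use the enthalpy $h$ and the enthalpy current $V$:
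\begin{equation}\label{E:HV}
h = \rho^{K/(1+K)}, \qquad V = hu, \qquad \kappa = \frac{K}{1-K}.
\end{equation}
Where $\rho > 0$, the equations \eqref{E:EULER}--\eqref{E:EOS} are equivalent (see Lemma \ref{L:CONS}) to
\begin{subequations}\label{E:REG}
\begin{gather}
V^\mu\nabla_\mu V^\nu + h\nabla^\nu h = 0, \label{E:REGV}\\
V^\mu\nabla_\mu h + \kappa h \dv V = 0, \label{E:REGH}\\
m(V,V) = -h^2, \qquad V^0 > 0, \qquad h \geq 0. \label{E:REGC}
\end{gather}
\end{subequations}
Here $\dv$ is the spacetime divergence. A \emph{regular solution} is a $C^1$ solution $(h,V)$ of \eqref{E:REG}. It may contain vacuum, and at vacuum points $V$ is null.

The solutions with $h \equiv 0$ are the null geodesic vectorfields. They are our background solutions. To describe them, let $\cO \subset \R^3$ be open and let $n:\cO \to \mathbb S^2$ be smooth. The light ray that leaves $y \in \cO$ in the direction $n(y)$ is located at time $t$ at
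\begin{equation}\label{E:PHI}
\Phi_t(y) = y + t\,n(y).
\end{equation}
The Jacobian matrix $n'(y)$ maps $\R^3$ into the plane $n(y)^\perp$. We denote its restriction to that plane by $B(y)$.

\begin{center}
{\large\textbf{Assumptions on $n$}}
\end{center}
\begin{itemize}
\item[\textbf{A1}] For each $y \in \cO$, the map $B(y)$ has no eigenvalue in $(-\infty,0]$.
\item[\textbf{A2}] For each $t \geq 0$, the map $\Phi_t$ is injective on $\cO$.
\end{itemize}
One example is $n = y/|y|$ on $\cO = \R^3\setminus\{0\}$, for which $B = \Id/|y|$. It leads to expanding shells of fluid. An example with $\cO = \R^3$ is given in Section \ref{S:ETERNAL}.

The following summary is made precise in Theorems \ref{T:GLOBAL}, \ref{T:ETERNAL}, and \ref{T:SHARP} and in Corollary \ref{C:LIFESPAN}.

\begin{quote}
\textbf{Main Results.} Let $1/5 < K < 1$ and let $n$ satisfy \textbf{A1}--\textbf{A2}. Smooth data with a large enough Lorentz factor and a direction of motion close enough to $n$ launch a future-global smooth regular solution. Along each flow line, $u^0$ grows like $t^{2K/(1-K)}$ and $\rho$ decays like $t^{-2(1+K)/(1-K)}$. The density may have compact support. There are also open sets of data with $\rho > 0$ on $\R^3$ and $E < \infty$ whose solutions are smooth on all of $\R^{1+3}$.

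If $0 < K \leq 1/5$, then no regular solution with nontrivial compactly supported density is future-global, unless the fluid is initially at rest at some point. For compactly supported data of the above type with Lorentz factor of order $\epsilon^{-1}$, the lifespan $T_\epsilon$ satisfies $T_\epsilon \approx \epsilon^{-2(1-K)/(1-5K)}$ when $K < 1/5$, and $\ln T_\epsilon \approx \epsilon^{-2}$ when $K = 1/5$.
\end{quote}

\begin{remark}
The energy need not be small. The small quantity is the inverse Lorentz factor, and it is measured with a weight that depends on position. In particular, in our solutions with everywhere positive density, the initial Lorentz factor is allowed to grow rapidly at spatial infinity, and openness refers to the Whitney $C^4$ topology.
\end{remark}

\begin{remark}
For $K \leq 1/5$, we prove that the statement of our existence theorem is false. We do not exclude global solutions of a different kind, for example with a stagnation point or with everywhere positive density. We also do not determine the nature of the breakdown.
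\end{remark}

\subsection{Motivation and earlier work}\label{SS:PREVIOUS}

Most of the known results on smooth solutions of \eqref{E:EULER} for large times concern singularities. Guo and Tahvildar-Zadeh \cite{GTZ} proved breakdown for large perturbations of constant states, and Christodoulou \cite{Chr} proved shock formation for small ones. In the finite energy case, Pan and Smoller \cite{PS} showed that smooth solutions with nontrivial compactly supported data blow up. Our compactly supported solutions fall outside of their class, because their velocity reaches the speed of light at the edge of the support.

For the non-relativistic equations, Serre \cite{Ser97} and Grassin \cite{Gra} constructed global smooth solutions describing a polytropic gas with an expansive velocity field. They used the symmetrization of Makino, Ukai, and Kawashima \cite{MUK}, which is valid at vacuum. Our notion of regular solution is modeled on that of \cite{MUK}, and \textbf{A1} is a transversal version of the spectral condition of \cite{Gra}. In even space dimensions, a rotating velocity field makes such solutions global in both time directions; see \cite{Ser15}, which also gives an obstruction in odd dimensions.

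For relativistic polytropic gases, LeFloch and Ukai \cite{LU} proved local existence with vacuum. Global smooth solutions have been obtained in spherical symmetry by Chen, Guo, and Hu \cite{CGH}, for rarefactive supersonic data, and by Disconzi, Hu, and Luo \cite{DHL}, for dilute gases with a physical vacuum boundary. We also mention the global spherically symmetric non-relativistic solutions near a constant state that were found by Abbrescia, Speck, and Yu \cite{ASY}.

The arguments of \cite{Ser97,Gra,DHL} use the fact that the speed of sound tends to zero with the density. This fails under \eqref{E:EOS}. In fact, multiplying $\rho$ by a positive constant is a symmetry of the equations, so a small density is of no help. When $K = 1/3$, conformal invariance yields explicit smooth solutions of finite energy \cite{FGMP,HNX}. For the other values of $K \in (0,1)$, we know of no earlier nontrivial global smooth solution of finite energy, with or without symmetry.

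Global solutions under \eqref{E:EOS} are known when the spacetime itself expands. This effect was first observed in Newtonian cosmology \cite{BRR}. Speck \cite{Spe} proved stability for $0 \leq K \leq 1/3$ under a time-integrability condition on the inverse scale factor. We use the same type of energy argument, in which the expansion supplies damping and the remaining terms are integrable in time. Oliynyk \cite{Oli} constructed stable cosmological fluids with unbounded Lorentz factor.

Several of our ingredients have counterparts elsewhere. The law $u^0 \sim t$ for $K = 1/3$ is the acceleration law of the relativistic fireball model \cite{Goo,Pac,PSN}. Theorem \ref{T:GLOBAL} proves it for smooth fast shells without symmetry. Formal lightlike limits of fluids are studied in \cite{AHN}, and a fluid variable ranging over the closed causal cone is used in \cite{LL}. The Robinson congruence \cite{Pen} was interpreted as a pressureless null fluid in \cite{AHNS}.

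\subsection{Outline of the analysis}

\subsubsection{The origin of the value $1/5$}
The following heuristic is not used in the proofs. Let $\theta$ be the inverse Lorentz factor. In the laboratory frame, sound separates from the fluid at a speed of order $\theta$ across the flow, and of order $\theta^2$ along it. By \textbf{A1}, the cross-section of a bundle of rays grows like $t^2$, so \eqref{E:REGH} suggests that $\theta \sim t^{-2\kappa}$. Transversal distances grow like $t$, while longitudinal distances do not grow. Sound therefore reaches only a small set of nearby rays if $\theta/t$ and $\theta^2$ have small integrals in time. This requires $4\kappa > 1$, which is $K > 1/5$.

\subsubsection{The degeneracy at the speed of light}
We describe $V$ by an amplitude $e^\ell$, a transversal velocity $q$, and a version of $\theta$. The natural energy controls $\theta\,d\ell$ but not $d\ell$, so it degenerates as $\theta \to 0$. However, $\theta$, $q$, and the spatial components of $d\theta$, $dq$, $\theta\,d\ell$ satisfy a closed symmetric hyperbolic system that is nondegenerate at $\theta = 0$ (Proposition \ref{P:SYSTEM}). Each of these unknowns is damped at the rate $2\kappa/t$ or $1/t$. All of the other coefficients vanish to second order in the unknowns and $1/t$. We solve this system in a shrinking tube around each ray, and then we patch the tubes together.

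\subsubsection{Breakdown for $K \leq 1/5$}
A degree argument confines a compact body without a stagnation point to a shell $||x| - t| \leq R$. The multiplier $(t - |x|)\partial_t$ then bounds the spacetime integral of $\rho$. On the other hand, the conservation laws imply $\int\rho\,d^3x \gtrsim t^{-4\kappa}$. Combining an integral identity with H\"older's inequality in this way is familiar from the non-relativistic theory; see \cite{MUK,Sid}.

\subsection{Outline of the article}
\begin{itemize}
\item Section \ref{S:NOTATION} fixes the notation.
\item Section \ref{S:FORM} rewrites the equations in a null frame.
\item Sections \ref{S:NORMS} and \ref{S:ENERGY} define and estimate the energies.
\item Section \ref{S:GLOBAL} proves the global existence theorem.
\item Section \ref{S:ETERNAL} constructs solutions on all of $\R^{1+3}$.
\item Section \ref{S:SHARP} treats the range $K \leq 1/5$.
\end{itemize}

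\section{Notation}\label{S:NOTATION}

Greek indices take the values $0,1,2,3$, the indices $i,k$ take the values $1,2,3$, and the frame indices $A,C$ take the values $1,2$. Repeated indices are summed. The rectangular components of $V$ are $(V^0,\vec V)$, and $v = \vec V/V^0$ is the three-velocity. A dot denotes the Euclidean inner product. The open ball with center $y$ and radius $r$ is $\cB(y,r)$. A ring, as in $\mathring\theta$, marks a value at $t = 0$. ``Smooth'' means $C^\infty$, up to the boundary if there is one.

For $t \geq 0$ and $T \in (0,\infty]$, we set
\begin{equation}\label{E:TAU}
\tau = \frac{1}{1+t}, \qquad \sigma = \min\{1,2\kappa\}, \qquad \cI(T) = 1 + \int_0^T \tau^{2\sigma}\,dt.
\end{equation}
Thus $\cI(\infty) < \infty$ if and only if $K > 1/5$.

The symbols $\lesssim$ and $\approx$ denote one-sided and two-sided bounds up to positive constants. In Sections \ref{S:ENERGY} and \ref{S:GLOBAL}, these constants may depend on $K$, on $n$, on the ball and frame under consideration, and on the number of derivatives. They never depend on $T$.

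\section{A Null Frame Formulation of the Relativistic Euler Equations}\label{S:FORM}

In this section $0 < K < 1$ is arbitrary, and $n$ satisfies \textbf{A1}--\textbf{A2}.

\subsection{Regular solutions}
Since $\rho = h^{2+1/\kappa}$, the energy-momentum tensor and the particle current $J = \rho^{1/(1+K)}u$ are given by
\begin{equation}\label{E:TJ}
T^{\mu\nu} = h^{1/\kappa}\big\{(1+K)V^\mu V^\nu + Kh^2m^{\mu\nu}\big\}, \qquad J = h^{1/\kappa}V.
\end{equation}
These expressions are continuous and vanish at vacuum.

\begin{lemma}[\textbf{Conservation laws}]\label{L:CONS}
Where $\rho > 0$, the systems \eqref{E:EULER}--\eqref{E:EOS} and \eqref{E:REG} are equivalent. Every regular solution satisfies $\nabla_\mu T^{\mu\nu} = 0$ and $\dv J = 0$ in the sense of distributions. Where $\rho > 0$, we have, for every unit vector $\nu \in \R^3$,
\begin{equation}\label{E:DEC}
T^{00} \geq \rho(u^0)^2, \qquad T^{00} - \nu_iT^{0i} \geq \frac{1-K}{2}\rho.
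\end{equation}
\end{lemma}

\begin{proof}
Where $h > 0$, we compute that
\[
(1+K)^{-1}\nabla_\mu T^{\mu\nu} = (\dv J)V^\nu + h^{1/\kappa}\big(V^\mu\nabla_\mu V^\nu + h\nabla^\nu h\big).
\]
By \eqref{E:REGC}, the last term is orthogonal to the timelike vector $V$. The sum therefore vanishes if and only if both terms do. The equation $\dv J = 0$ is \eqref{E:REGH}.

To include vacuum, let $\psi$ be smooth, equal to $0$ near $0$, and equal to $1$ on $[1,\infty)$. By \eqref{E:REGH}, both $J^\mu\nabla_\mu h$ and $T^{\mu\nu}\nabla_\mu h$ are locally $O(h^{1+1/\kappa})$. Hence the divergences of $\psi(h/\delta)J$ and $\psi(h/\delta)T$ are locally $O(\delta^{1/\kappa})$, and we let $\delta \to 0$.

Finally, $T^{00} = (1+K)\rho(u^0)^2 - K\rho \geq \rho(u^0)^2$. Since $(u^0)^2 = (1-|v|^2)^{-1}$,
\[
T^{00} - \nu_iT^{0i} \geq \Big(\frac{1+K}{1+|v|} - K\Big)\rho \geq \frac{1-K}{2}\rho. \qedhere
\]
\end{proof}

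\subsection{The frame and the fluid variables}
Because $n'$ takes its values in $n^\perp$, we have $\det\Phi_t' = \det(\Id + tB)$. This is nonzero for $t \geq 0$ by \textbf{A1}. By \textbf{A2}, $(t,y)$ are therefore smooth coordinates on
\[
\cM_T = \{(t,\Phi_t(y)) : 0 \leq t < T,\ y \in \cO\},
\]
which is relatively open in $[0,T)\times\R^3$. \emph{Until the end of Section \ref{S:ETERNAL}, $\partial_0 = \partial_t$ and $\partial_i$ refer to the coordinates $(t,y)$.}

Fix a closed ball $\overline{\cB} \subset \cO$ and a smooth orthonormal basis $e_1(y),e_2(y)$ of $n(y)^\perp$ on a neighborhood of it. We regard the $e_A$ as spacetime vectors with vanishing time component. We complete them to a frame by the vectors with rectangular components
\[
L = (1,n), \qquad \Lb = \tfrac12(1,-n).
\]
These are null, $m(L,\Lb) = -1$, and $L = \partial_t$.

Suppose that $m(V,\Lb) < 0$, which is automatic if $h > 0$. We define $\ell$, $\theta$, and $q = q^Ae_A$ by
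\begin{equation}\label{E:VARS}
e^\ell = \tfrac12(V^0 + \vec V\cdot n), \qquad \theta = e^{-\ell}h, \qquad q = e^{-\ell}\big(\vec V - (\vec V\cdot n)n\big).
\end{equation}
They do not depend on the choice of the $e_A$. The conditions \eqref{E:REGC} say that $\theta \geq 0$ and
\begin{equation}\label{E:D}
V = e^\ell D, \qquad D = L + q^Ae_A + w\Lb, \qquad w = \tfrac12(|q|^2 + \theta^2).
\end{equation}
In particular, where $\theta > 0$,
\begin{equation}\label{E:PHYS}
u^0 = \frac{1 + w/2}{\theta}, \qquad \rho = (e^\ell\theta)^{2+1/\kappa}.
\end{equation}

For a vector $Z$, we define
\begin{gather*}
\chi_A(Z) = e_A\cdot Zn, \qquad \omega_{CA}(Z) = e_A\cdot Ze_C, \qquad a(Z) = \tfrac12q^A\chi_A(Z),\\
b_A(Z) = (1 - w/2)\chi_A(Z) + q^C\omega_{CA}(Z) + q^Aa(Z).
\end{gather*}
We will also use the vectorfields $X_A$, the one-forms $\eta,\zeta$, and the function $G$ given by
\[
X_A = e_A + q^A\Lb, \qquad \zeta = \theta\,d\ell, \qquad \eta = d\theta + \zeta, \qquad G = b_A(X_A) + \theta^2a(\Lb).
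\]
Note that $\eta = e^{-\ell}dh$.

\begin{proposition}[\textbf{The equations in the null frame}]\label{P:FRAME}
The equations \eqref{E:REGV}--\eqref{E:REGH} are equivalent to
\begin{subequations}\label{E:FRAME}
\begin{align}
\kappa^{-1}\eta(D) + \theta X_Aq^A + \theta^2(2\eta - \zeta)(\Lb) &= -\theta G, \label{E:FA}\\
D\ell - \theta\eta(\Lb) &= a(D), \label{E:FB}\\
Dq^A + \theta\eta(X_A) &= -b_A(D). \label{E:FC}
\end{align}
\end{subequations}
They imply that $D\theta = \theta\Theta$, where
\begin{equation}\label{E:THETA}
\Theta = -\kappa\big\{X_Aq^A + \theta(2\eta - \zeta)(\Lb) + G\big\} - \theta\eta(\Lb) - a(D).
\end{equation}
\end{proposition}

\begin{proof}
The $X_A$ are orthonormal and orthogonal to $D$ and $\Lb$. Moreover, $m(D,\Lb) = -1$ and $m(D,D) = -\theta^2$. Hence
\begin{equation}\label{E:MINV}
m^{-1} = X_A\otimes X_A - D\otimes\Lb - \Lb\otimes D + \theta^2\Lb\otimes\Lb.
\end{equation}
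Since $(0,n) = \frac12L - \Lb$, the derivatives of the frame are
\begin{gather*}
\nabla_ZL = \chi_A(Z)e_A, \qquad \nabla_Z\Lb = -\tfrac12\chi_A(Z)e_A,\\
\nabla_Ze_C = \chi_C(Z)\big(\Lb - \tfrac12L\big) + \omega_{CA}(Z)e_A.
\end{gather*}
Differentiating the coefficients in \eqref{E:D} contributes $(Zq^A)X_A + \theta(Z\theta)\Lb$ to $\nabla_ZD$. It follows that
\begin{gather*}
m(\nabla_ZD,\Lb) = a(Z), \qquad m(\nabla_ZD,X_A) = Zq^A + b_A(Z),\\
m(\nabla_ZD,D) = -\theta Z\theta.
\end{gather*}
With \eqref{E:MINV}, this gives
\begin{equation}\label{E:DIVD}
\dv D = X_Aq^A - a(D) + \theta\Lb\theta + G.
\end{equation}

After division by $e^{2\ell}$, equation \eqref{E:REGV} reads $(D\ell)D + \nabla_DD + \theta\eta^\sharp = 0$, where $\eta^\sharp$ is the vector dual to $\eta$. Its inner products with $\Lb$ and $X_A$ give \eqref{E:FB} and \eqref{E:FC}. Its inner product with $D$ vanishes identically. Similarly, \eqref{E:REGH} reads $\kappa^{-1}\eta(D) + \theta(D\ell + \dv D) = 0$. By \eqref{E:FB}, \eqref{E:DIVD}, and $d\theta = \eta - \zeta$, this is \eqref{E:FA}. The last claim follows from $D\theta = \eta(D) - \theta D\ell$.
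\end{proof}

\subsection{Matrix notation}
Let $\Xi = (\eta,\zeta,dq^1,dq^2)^T$ and $\Xi_\nu = \Xi(\partial_\nu) \in \R^4$. Let $P = \diag(\kappa^{-1},1,1,1)$. Let $S^A$ be the $4\times4$ matrix with the entry $1$ in the positions $(1,2+A)$ and $(2+A,1)$. Let $S$ have the entry $2$ in the position $(1,1)$ and the entry $-1$ in the positions $(1,2)$ and $(2,1)$. All other entries of $S^A$ and $S$ are zero. We define symmetric matrices $M^\nu$ and a vector $F$ by
\begin{equation}\label{E:MDEF}
\begin{gathered}
M^\nu\partial_\nu = PD + \theta S^AX_A + \theta^2S\Lb,\\
F = \big(-\theta G,\ \theta a(D),\ -b_1(D),\ -b_2(D)\big)^T.
\end{gathered}
\end{equation}
They are functions of $(t,y,\theta,q)$. After \eqref{E:FB} is multiplied by $\theta$, the system \eqref{E:FRAME} becomes
\begin{equation}\label{E:MATRIX}
M^\nu\Xi_\nu = F.
\end{equation}
We have
\begin{equation}\label{E:M0}
M^0 = (1 + w/2)P + \tfrac12\theta q^AS^A + \tfrac12\theta^2S.
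\end{equation}
We fix $\delta_0 = \delta_0(K) > 0$ such that $M^0 \geq P/2$ whenever $\theta^2 + |q|^2 < \delta_0$.

\begin{remark}\label{R:POSITIVE}
Let $W = (\theta,\ell,q^1,q^2)^T$. Then $\Xi = \mathsf E\,dW$, where $\mathsf E = \left(\begin{smallmatrix}1&\theta\\0&\theta\end{smallmatrix}\right)\oplus\Id$. If $\theta > 0$ and $\theta^2 + |q|^2 < \delta_0$, then \eqref{E:FRAME} is equivalent to the symmetric hyperbolic system $\mathsf E^TM^\nu\mathsf E\,\partial_\nu W = \mathsf E^TF$. We use this form only for local existence away from vacuum.
\end{remark}

\subsection{The differentiated system}
Our main unknown is
\[
U = (\theta,q^1,q^2,\Xi_1,\Xi_2,\Xi_3) \in \mathscr U, \qquad \mathscr U = \{U \in \R^{15} : \theta^2 + |q|^2 < \delta_0\}.
\]

\begin{definition}[\textbf{Orders of vanishing}]
The symbol $O_j$ denotes a finite sum of terms, each of which is a monomial of degree $j$ in $(\tau,U)$ times a smooth function of $(y,\tau,U) \in \overline{\cB}\times[0,1]\times\mathscr U$. The smooth functions do not depend on the solution.
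\end{definition}

We will use two rules.
\begin{itemize}
\item[(R1)] If an $O_j$ function depends only on $(y,\tau,\theta,q)$, then its total derivative with respect to $y^k$ is again $O_j$. The reason is that $\partial_k\theta = \eta_k - \zeta_k$ and $\partial_kq^A$ are linear in $U$.
\item[(R2)] If $f = O_j$ vanishes at $U = 0$, then $f = O_{j-1}U$. This follows from the formula $f = \int_0^1\partial_Uf(y,\tau,sU)U\,ds$.
\end{itemize}

\begin{lemma}[\textbf{Structure of the coefficients}]\label{L:COEFF}
The coordinate components of $\Lb$, $X_A$, and $D - \partial_t$ are $O_0$, $O_1$, and $O_2$ respectively. Furthermore,
\begin{equation}\label{E:COEFF}
a(D) = O_3, \qquad b_A(D) = \tau q^A + O_3, \qquad G = 2\tau + O_2,
\end{equation}
and hence
\begin{equation}\label{E:MF}
M^0 = P + O_2, \qquad M^i = O_2, \qquad F = -\tau(2\theta,0,q^1,q^2)^T + O_3.
\end{equation}
The quantities $D - \partial_t$, $M^i$, and $F$ vanish when $(\theta,q) = 0$.
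\end{lemma}

\begin{proof}
By \textbf{A1}, the map $Q = (\tau\Id + (1-\tau)B)^{-1}$ on $n^\perp$ is a smooth function of $(y,\tau) \in \overline{\cB}\times[0,1]$. We have $(\Id + tB)^{-1} = \tau Q$ and $BQ = \Id + O_1$. Inverting $\Phi_t' = \Id + tn'$, we find that
\[
e_A = \tau(Qe_A)^i\partial_i, \qquad \Lb = \tfrac12\partial_t - \big(n - (1-\tau)Qn'n\big)^i\partial_i.
\]
This proves the first claim. Applying these vectorfields to $n(y)$ gives $e_An = \tau BQe_A$ and $\Lb n = -\tau Qn'n$. Since the frame depends only on $y$, we obtain
\begin{gather*}
\chi_A(L) = 0, \qquad \chi_A(e_C) = \tau\delta_{AC} + O_2, \qquad \chi_A(\Lb) = O_1,\\
\omega(L) = 0, \qquad \omega(e_C) = O_1, \qquad \omega(\Lb) = O_0.
\end{gather*}
Therefore $\chi_A(D) = \tau q^A + O_3$, $\omega(D) = O_2$, $\chi_A(X_C) = \tau\delta_{AC} + O_2$, and $\omega(X_C) = O_1$. The remaining claims follow by substitution into the definitions.
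\end{proof}

\begin{proposition}[\textbf{A symmetric hyperbolic system valid at vacuum}]\label{P:SYSTEM}
For every smooth regular solution with $U \in \mathscr U$, we have
\begin{equation}\label{E:SYSTEM}
\partial_tU + \bC^i\partial_iU + \tau\bL U = \bR U.
\end{equation}
The coefficients have the following properties.
\begin{enumerate}
\item $\bL$ is constant and diagonal, with diagonal entries in $\{1,2\kappa\}$.
\item $\bC^i = O_2$ and $\bR = O_2$, and $\bC^i$ vanishes at $U = 0$.
\item There is a symmetric matrix $\bH(\theta,q)$ such that the $\bH\bC^i$ are symmetric. There is a constant positive diagonal matrix $\bP$ such that $\bH \geq \bP/2$ and $\bH - \bP$ is homogeneous quadratic in $(\theta,q)$.
\end{enumerate}
In addition, $D = (1 + w/2)(\partial_t + c^i\partial_i)$, where $c^i = O_2$ vanishes at $U = 0$, and
\begin{equation}\label{E:TRANSPORT}
(\partial_t + c^i\partial_i)\ell = O_2, \qquad (\partial_t + c^i\partial_i)\theta = (-2\kappa\tau + O_2)\theta.
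\end{equation}
\end{proposition}

\begin{proof}
By \eqref{E:MATRIX} and \eqref{E:MF}, the time component of $\Xi$ is a function of $(y,\tau,U)$:
\begin{equation}\label{E:XI0}
\Xi_0 = (M^0)^{-1}(F - M^i\Xi_i) = -\tau(2\kappa\theta,0,q^1,q^2)^T + O_3.
\end{equation}
It vanishes at $U = 0$. In particular,
\begin{equation}\label{E:LOW}
\partial_t\theta = \eta_0 - \zeta_0 = -2\kappa\tau\theta + O_3, \qquad \partial_tq^A = -\tau q^A + O_3.
\end{equation}
We substitute \eqref{E:XI0} wherever $\Xi_0$ occurs undifferentiated. Then $\Xi(\Lb) = O_1$ and $\Xi(X_A) = O_2$. Equations \eqref{E:FB}, \eqref{E:THETA}, and \eqref{E:COEFF} now give
\begin{equation}\label{E:DL}
D\ell = O_2, \qquad \Theta = -2\kappa\tau + O_2.
\end{equation}
This proves \eqref{E:TRANSPORT}.

Next we apply $\partial_k$ to \eqref{E:MATRIX}. The one-forms $\eta$ and $\zeta$ are not closed. With $\mathbf e = (1,1,0,0)^T$, we have
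\[
\partial_k\Xi_\nu = \partial_\nu\Xi_k + (\partial_k\theta\,\partial_\nu\ell - \partial_\nu\theta\,\partial_k\ell)\,\mathbf e.
\]
Hence
\begin{equation}\label{E:DIFF}
M^\nu\partial_\nu\Xi_k = \partial_kF - (\partial_kM^\nu)\Xi_\nu - Y_k,
\end{equation}
where $Y_k = (\partial_k\theta\,\partial_\nu\ell - \partial_\nu\theta\,\partial_k\ell)M^\nu\mathbf e$. The key point is that $Y_k$ is a smooth function of $(y,\tau,U)$, although $d\ell$ is not. Indeed, \eqref{E:MDEF} and $D\theta = \theta\Theta$ give
\begin{align*}
Y_k &= \big(\partial_k\theta\,D\ell - \Theta\zeta_k\big)P\mathbf e + \big(\partial_k\theta\,\zeta(X_A) - \zeta_kX_A\theta\big)S^A\mathbf e\\
&\quad + \theta\big(\partial_k\theta\,\zeta(\Lb) - \zeta_k\Lb\theta\big)S\mathbf e.
\end{align*}
By \eqref{E:DL}, it follows that $Y_k = \tau(2\zeta_k,2\kappa\zeta_k,0,0)^T + O_3$. By \eqref{E:MF} and (R1), we have $(\partial_kM^\nu)\Xi_\nu = O_3$ and
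\[
\partial_kF = -\tau(2\eta_k - 2\zeta_k,\ 0,\ \partial_kq^1,\ \partial_kq^2)^T + O_3.
\]
The right-hand side of \eqref{E:DIFF} is thus $-\tau P\Lambda\Xi_k + O_3$, where $\Lambda = \diag(2\kappa,2\kappa,1,1)$. Multiplying by $(M^0)^{-1} = P^{-1} + O_2$, we obtain
\begin{equation}\label{E:HIGH}
\partial_t\Xi_k + (M^0)^{-1}M^i\partial_i\Xi_k + \tau\Lambda\Xi_k = O_3.
\end{equation}

The functions $\Xi_\nu$, $\partial_kF$, and $Y_k$ vanish at $U = 0$. So do the remainders in \eqref{E:LOW} and \eqref{E:HIGH}, and by (R2) they have the form $O_2U$. These two equations make up \eqref{E:SYSTEM}. Property (3) holds with $\bH = \diag(\Id_3,M^0,M^0,M^0)$, by \eqref{E:M0}.
\end{proof}

\section{Norms, Energies, and Shrinking Tubes}\label{S:NORMS}

From here through Section \ref{S:GLOBAL}, we fix $T \in (0,\infty]$ with $\cI = \cI(T) < \infty$. We set
\begin{equation}\label{E:WEIGHT}
\phi(t) = \frac12\Big(\frac{\tau^{2\sigma}}{\cI} + \sigma\tau^{1+\sigma}\Big), \qquad \lambda(t) = 2 - \int_0^t\phi(s)\,ds.
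\end{equation}
Then $\int_0^T\phi\,dt \leq 1$, and so $1 \leq \lambda \leq 2$ on $[0,T)$.

\begin{definition}[\textbf{Size of the data}]
Smooth data on $\cO$ are smooth functions $\mathring\theta \geq 0$, $\mathring\ell$, and $\mathring q \in n^\perp \subset \R^3$. They determine $(\mathring h,\mathring V)$ by \eqref{E:VARS}--\eqref{E:D}. Their size at a point is
\[
\cD(y) = \sum_{|\alpha|\leq4}\big(|\partial^\alpha\mathring\theta| + |\partial^\alpha\mathring q|\big)(y) + \sum_{|\alpha|\leq3}\sum_{k=1}^3\big|\partial^\alpha(\mathring\theta\,\partial_k\mathring\ell)\big|(y).
\]
Here and below, $\partial^\alpha$ denotes derivatives with respect to $y$.
\end{definition}

\begin{definition}[\textbf{Tubes and energies}]
Suppose that $\overline{\cB}(y_0,2r) \subset \cO$. The \emph{tube} with center $y_0$ and parameter $r$ is
\[
\cT = \{(t,y) : 0 \leq t < T,\ y \in \cB_t\}, \qquad \cB_t = \overline{\cB}\big(y_0,r\lambda(t)\big).
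\]
We fix a basis $e_A$ on $\cB_0$. For a solution on $\cT$ and an integer $N \geq 3$, we define
\[
\cE_N(t) = \sum_{|\alpha|\leq N}\int_{\cB_t}\partial^\alpha U\cdot\bH\,\partial^\alpha U\,d^3y.
\]
All norms of $U(t)$ are taken over $\cB_t$. By Proposition \ref{P:SYSTEM}, $\cE_N \approx \|U\|_{H^N}^2$.
\end{definition}

\section{Sobolev Estimates and Energy Inequalities}\label{S:ENERGY}

\begin{lemma}[\textbf{Sobolev estimates}]\label{L:SOBOLEV}
Let $N \geq 3$ and $f = O_2$. Suppose that $\|U\|_{C^1} \leq 1$ and $\theta^2 + |q|^2 \leq \delta_0/2$ on $\cB_t$, and set $\gamma = \tau + \|U\|_{C^1}$. Then $\|f\|_{C^1} \lesssim \gamma^2$, and for $|\alpha| \leq N$,
\[
\|fU\|_{H^N} + \big\|\partial^\alpha(f\partial_iU) - f\partial^\alpha\partial_iU\big\|_{L^2} \lesssim \gamma^2\|U\|_{H^N}.
\]
\end{lemma}

\begin{proof}
Each term of $f$ is a smooth function times two factors taken from $(\tau,U)$. The chain rule gives the $C^1$ bound. Proposition \ref{P:MOSER} gives $\|f\|_{H^N} \lesssim \gamma^2 + \gamma\|U\|_{H^N}$. By the same proposition, the left-hand side of the claimed estimate is
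\[
\lesssim \|f\|_{C^1}\|U\|_{H^N} + \|f\|_{H^N}\|U\|_{C^1}.
\]
We conclude by using $\|U\|_{C^1} \leq \gamma$ and $\|U\|_{C^1} \lesssim \|U\|_{H^N}$.
\end{proof}

\begin{proposition}[\textbf{Energy inequalities}]\label{P:ENERGY}
Fix a center $y_0$, a parameter $r$, and a number $r_* \in (0,r]$. There are constants $\epsilon_0 > 0$ and $C_N \geq 1$, independent of $T$, with the following property. Suppose that a smooth regular solution on $\cT\cap\{t < T'\}$, where $T' \leq T$, satisfies
\begin{equation}\label{E:BOOT}
\|U(t)\|_{H^3} \leq \epsilon_0\,\cI^{-1/2}\tau^\sigma.
\end{equation}
Then for all unit vectors $\nu \in \R^3$ and all $\xi \in \R^{15}$,
\begin{equation}\label{E:SPEED}
|\xi\cdot\bH\bC^i\nu_i\,\xi| \leq r_*\phi\ \xi\cdot\bH\xi, \qquad |c| \leq \tfrac12r_*\phi.
\end{equation}
Furthermore, for every $N \geq 3$ and $0 \leq t < T'$,
\begin{equation}\label{E:DECAY}
\|U(t)\|_{H^N} \leq C_N\tau^\sigma\|U(0)\|_{H^N}.
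\end{equation}
\end{proposition}

\begin{proof}
Let $\epsilon_0 \leq 1$ be so small that, by Sobolev embedding, Lemma \ref{L:SOBOLEV} applies. Since $\sigma \leq 1$ and $\cI \geq 1$, the assumption \eqref{E:BOOT} implies that
\begin{equation}\label{E:GAMMA}
\gamma^2 \lesssim \phi, \qquad \gamma\|U\|_{C^1} \lesssim \epsilon_0\phi.
\end{equation}
By (R2), we have $|\bC^i| + |c| \lesssim \gamma|U| \lesssim \epsilon_0\phi$. This gives \eqref{E:SPEED} if $\epsilon_0$ is small. We make no further restriction on $\epsilon_0$, so it does not depend on $N$.

Let $|\alpha| \leq N$ and $\dot U = \partial^\alpha U$. By \eqref{E:SYSTEM}, Lemma \ref{L:SOBOLEV}, and \eqref{E:GAMMA},
\[
\partial_t\dot U + \bC^i\partial_i\dot U + \tau\bL\dot U = f_\alpha, \qquad \|f_\alpha\|_{L^2} \lesssim \phi\|U\|_{H^N}.
\]
We multiply by $2\bH\dot U$ and integrate over $\cB_t$, whose radius has the derivative $-r\phi$. With $\nu$ denoting the outward unit normal, we obtain
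\begin{align*}
\frac{d}{dt}\int_{\cB_t}\dot U\cdot\bH\dot U &= -\int_{\partial\cB_t}\dot U\cdot\bH\big(r\phi + \bC^i\nu_i\big)\dot U - 2\tau\int_{\cB_t}\dot U\cdot\bH\bL\dot U\\
&\quad + \int_{\cB_t}\dot U\cdot\big\{\partial_t\bH + \partial_i(\bH\bC^i)\big\}\dot U + 2\int_{\cB_t}\dot U\cdot\bH f_\alpha.
\end{align*}
The boundary term is non-positive by \eqref{E:SPEED}. Since $\bP\bL \geq \sigma\bP$ and $|\bH - \bP| \lesssim \gamma^2$, we have
\[
\dot U\cdot\bH\bL\dot U \geq \sigma\,\dot U\cdot\bH\dot U - C\gamma^2|\dot U|^2.
\]
By \eqref{E:LOW} and Lemma \ref{L:SOBOLEV}, the matrix in braces has norm $\lesssim \gamma^2$. Summing over $\alpha$, we arrive at
\[
\frac{d}{dt}\cE_N \leq \big(-2\sigma\tau + C(N)\phi\big)\cE_N.
\]
Since $\int_0^T\phi\,dt \leq 1$, Gronwall's inequality yields $\cE_N(t) \leq e^{C(N)}\tau^{2\sigma}\cE_N(0)$. This is \eqref{E:DECAY}.
\end{proof}

\begin{lemma}[\textbf{Uniqueness}]\label{L:UNIQUE}
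Consider a solution as in Proposition \ref{P:ENERGY}. Let $\cT'$ be a tube with center $y_0'$ and parameter $r' \geq r_*$, possibly equal to $\cT$. Set
\[
\psi(t,y) = \big(r\lambda(t) - |y - y_0|\big)_+\big(r'\lambda(t) - |y - y_0'|\big)_+.
\]
Then every smooth regular solution on $\cT\cap\cT'\cap\{t < T'\}$ with the same data agrees with the given one on the set $\{\psi > 0\}$.
\end{lemma}

\begin{proof}
The time slices of $\{\psi > 0\}$ decrease with $t$. Suppose that the two solutions agree on this set up to a time $t_1 \in [0,T')$. By uniform continuity, the variables \eqref{E:VARS} of the second solution are defined there for a slightly longer time, and its array $\widetilde U$ stays in a compact subset of $\mathscr U$. The difference $Z = \widetilde U - U$ then satisfies $|\partial_tZ + \bC^i\partial_iZ| \leq C|Z|$, where the coefficients are evaluated at $U$.

The weight $\psi$ is Lipschitz. Applying \eqref{E:SPEED} to each of its two factors shows that $\bH(\partial_t\psi + \bC^i\partial_i\psi) \leq 0$ almost everywhere. Hence
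\[
\frac{d}{dt}\int\psi\,Z\cdot\bH Z\,d^3y \leq C\int\psi\,Z\cdot\bH Z\,d^3y,
\]
and so $Z = 0$. By \eqref{E:SPEED}, the integral curves of $\partial_t + c^i\partial_i$ stay in $\{\psi > 0\}$ when they are followed backward. The first equation in \eqref{E:TRANSPORT} therefore shows that the two functions $\ell$ also agree. Thus the set of times up to which the solutions agree is open and closed in $[0,T')$.
\end{proof}

\section{The Global Existence Theorem}\label{S:GLOBAL}

We first solve the equations in a single tube.

\begin{proposition}[\textbf{Existence in a tube}]\label{P:TUBE}
Fix $y_0$, $r$, and $r_*$ as in Proposition \ref{P:ENERGY}. There is a constant $\epsilon_1 > 0$, independent of $T$, such that all smooth data with $\cD \leq \epsilon_1\cI^{-1/2}$ on $\cB_0$ launch a smooth regular solution on $\cT$ that satisfies \eqref{E:BOOT}.
\end{proposition}

\begin{proof}
We have $\|U(0)\|_{H^3} \lesssim \sup_{\cB_0}\cD$. We choose $\epsilon_1$ so that $C_3\|U(0)\|_{H^3} \leq \frac14\epsilon_0\cI^{-1/2}$. We then replace $\mathring\theta$ by $\mathring\theta + \delta$ and leave $\mathring\ell$ and $\mathring q$ unchanged. As $\delta \downarrow 0$, the modified array $U(0)$ converges to the original one in $C^\infty(\cB_0)$. For small $\delta$, the modified data therefore satisfy
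\begin{equation}\label{E:DATA}
C_3\|U(0)\|_{H^3} \leq \tfrac12\epsilon_0\cI^{-1/2}.
\end{equation}

Let $T_*$ be the supremum of the times $T' \leq T$ such that the modified data have a smooth solution on $\cT\cap\{t < T'\}$ that satisfies $\theta > 0$ and \eqref{E:BOOT}. By Remark \ref{R:POSITIVE} and Proposition \ref{P:LOCAL}, $T_* > 0$. By Lemma \ref{L:UNIQUE}, these solutions are restrictions of a single solution on $\cT\cap\{t < T_*\}$.

The estimate \eqref{E:DECAY} bounds all $y$-derivatives of $U$, uniformly in $\delta$. We regard \eqref{E:TRANSPORT} as a pair of linear transport equations. Their coefficients have bounded $y$-derivatives, and their backward characteristics stay in $\cT$ by \eqref{E:SPEED}. On bounded time intervals, integration along the characteristics bounds $\ell$ and all of its $y$-derivatives, uniformly in $\delta$. It also bounds $\theta$ from below by a positive multiple of $\delta$. The equations \eqref{E:SYSTEM} and \eqref{E:TRANSPORT} then bound all time derivatives.

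Suppose that $T_* < T$. By these bounds, the solution extends smoothly to $t = T_*$, with $\theta > 0$. By \eqref{E:DECAY} and \eqref{E:DATA}, it satisfies \eqref{E:BOOT} with $\epsilon_0/2$ in place of $\epsilon_0$. Proposition \ref{P:LOCAL} continues it for a short time, during which \eqref{E:BOOT} persists. The continuation is smooth across $t = T_*$, because the equations determine all time derivatives there. This contradicts the definition of $T_*$. Hence $T_* = T$.

Finally, the Arzel\`a--Ascoli theorem gives a sequence $\delta \to 0$ along which $(\theta,\ell,q)$ converges with all derivatives on compact subsets of $\cT$. The limit has the original data and satisfies $\theta \geq 0$, \eqref{E:FRAME}, and \eqref{E:BOOT}.
\end{proof}

\begin{theorem}[\textbf{Global existence}]\label{T:GLOBAL}
Let $0 < K < 1$ and let $n:\cO \to \mathbb S^2$ satisfy \textbf{A1}--\textbf{A2}. There is a continuous function $\varepsilon:\cO \to (0,\infty)$ with the following property. Let $T \in (0,\infty]$ satisfy $\cI(T) < \infty$. In particular, $T = \infty$ is allowed if $K > 1/5$. Then all smooth data with
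\begin{equation}\label{E:SMALL}
\cD(y) < \varepsilon(y)\,\cI(T)^{-1/2} \qquad \text{for all } y \in \cO
\end{equation}
launch a unique smooth regular solution on $\cM_T$. Moreover:
\begin{enumerate}
\item For every compact set $\mathcal K \subset \cO$ and every $\alpha$, the function $(1+t)^\sigma|\partial^\alpha(\theta,q)|$ is bounded on $[0,T)\times\mathcal K$.
\item If $\mathring\theta > 0$ on $\cO$, then $\rho > 0$ on $\cM_T$. If $\mathring\theta$ has compact support in $\cO$, then $\rho$ vanishes for $y$ outside of a fixed compact subset of $\cO$.
\item Suppose that $K > 1/5$ and $T = \infty$. Along each flow line $x(t)$ that starts in $\{\mathring\theta > 0\}$, the quantities
\[
t^{-2K/(1-K)}u^0 \qquad \text{and} \qquad t^{2(1+K)/(1-K)}\rho
\]
have finite positive limits as $t \to \infty$. The quantities $x(t)/t$ and $t - |x(t)|$ have finite limits, so the flow line ends at a point of future null infinity.
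\end{enumerate}
\end{theorem}

\begin{proof}
Choose a family of closed balls $\overline{\cB}(y_j,2r_j) \subset \cO$ that is locally finite in $\cO$ and such that the balls $\cB(y_j,r_j/2)$ cover $\cO$. Let $\cT_j$ be the corresponding tubes. Each closed ball meets only finitely many members of the family. Let $r_{*j} > 0$ be the least of the parameters of the balls that meet the $j$th one, itself included. Let $\epsilon_{1j}$ be the constant given by Proposition \ref{P:TUBE} for $(y_j,r_j,r_{*j})$. By local finiteness, there is a continuous function $\varepsilon > 0$ with $\varepsilon \leq \epsilon_{1j}$ on $\overline{\cB}(y_j,2r_j)$ for every $j$. It does not depend on $T$.

Under \eqref{E:SMALL}, there is a solution on each $\cT_j$. By Lemma \ref{L:UNIQUE}, the restrictions of these solutions to the cylinders $[0,T)\times\cB(y_j,r_j)$ agree on the overlaps. They define a smooth regular solution on $\cM_T$. Uniqueness follows from the same lemma with $\cT' = \cT = \cT_j$. Statement (1) follows from \eqref{E:DECAY}.

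Let $(t,y)$ be a point with $y \in \cB(y_j,r_j/2)$. By \eqref{E:SPEED}, the integral curve of $D$ through this point stays over $\cB(y_j,r_j)$ for all times in $[0,T)$. By \eqref{E:TRANSPORT}, $\theta$ is either positive along the whole curve or zero along the whole curve. This proves (2), because only finitely many of the balls meet a given compact subset of $\cO$.

Finally, consider such a curve with $\theta > 0$. By \eqref{E:TRANSPORT}, \eqref{E:SPEED}, and \eqref{E:GAMMA}, the time derivatives of
\[
y(t), \qquad \ell, \qquad \ln\big((1+t)^{2\kappa}\theta\big)
\]
along it are $\lesssim \phi$ in absolute value. These three quantities therefore converge. Since $w \to 0$, the claims about $u^0$ and $\rho$ follow from \eqref{E:PHYS}. Since $x = y + tn(y)$, we have $x/t = n(y) + O(1/t)$ and $|x| = t + n(y)\cdot y + O(1/t)$. This completes the proof of (3).
\end{proof}

\section{Solutions on All of Minkowski Spacetime}\label{S:ETERNAL}

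We now apply Theorem \ref{T:GLOBAL} to the Robinson congruence. Let $\mathbf k = (0,0,1)$ and
\begin{equation}\label{E:HOPF}
n(y) = \frac{(1 - |y|^2)\mathbf k + 2y^3\,y + 2\,y\times\mathbf k}{1 + |y|^2}, \qquad y = (y^1,y^2,y^3) \in \R^3.
\end{equation}

\begin{lemma}\label{L:HOPF}
Both $n$ and $-n$ are unit vectorfields that satisfy \textbf{A1}--\textbf{A2} with $\cO = \R^3$. For both of them, $\cM_\infty = [0,\infty)\times\R^3$.
\end{lemma}

\begin{proof}
Let $Y$ be the numerator in \eqref{E:HOPF}, and let $\beta = \mathbf k + y\times\mathbf k$. Direct computation gives
\[
|Y| = 1 + |y|^2 = \beta\cdot Y, \qquad Y'\xi = 2y^3\xi + 2\,\xi\times\beta.
\]
If $\xi \perp n$, then $B\xi$ is the projection of $Y'\xi/|Y|$ onto $n^\perp$. The projection of $\xi\times\beta$ is $(\beta\cdot n)\,\xi\times n = \xi\times n$. Thus
\[
B\xi = \frac{2}{1 + |y|^2}\big(y^3\xi + \xi\times n\big).
\]
The eigenvalues $2(y^3 \pm \mathrm i)/(1 + |y|^2)$ are not real, so \textbf{A1} holds for $n$ and for $-n$. For every $t \in \R$, the map $\Phi_t$ is then a local diffeomorphism of $\R^3$. It is proper, because $|\Phi_t(y) - y| = |t|$. Hence it is a covering map, and therefore a diffeomorphism of $\R^3$.
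\end{proof}

We recall that a condition of the form ``the $4$-jet of the data lies in a given open subset of the jet bundle at every point'' defines an open set in the Whitney $C^4$ topology.

\begin{theorem}[\textbf{Eternal solutions}]\label{T:ETERNAL}
Let $1/5 < K < 1$ and let $\mathsf e:\R^3 \to (0,\infty)$ be smooth. There is a set $\mathscr D$ of smooth data $(\mathring\rho,\mathring v)$ on $\R^3$, with $\mathring\rho > 0$ and $|\mathring v| < 1$, that has the following properties.
\begin{enumerate}
\item $\mathscr D$ is open in the Whitney $C^4$ topology, and it contains data with $T^{00}|_{t=0} = \mathsf e$.
\item Every element of $\mathscr D$ launches a unique smooth solution of \eqref{E:EULER}--\eqref{E:EOS} on $\R^{1+3}$ with $\rho > 0$.
\item If $\mathsf e \in L^1(\R^3)$, then each of these solutions has finite and constant energy.
\end{enumerate}
There are also smooth regular solutions on $\R^{1+3}$ whose density is nontrivial and compactly supported at each time.
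\end{theorem}

\begin{proof}
The system \eqref{E:REG} is invariant under the time reversal
\[
(h,V^0,\vec V)(t,x) \mapsto (h,V^0,-\vec V)(-t,x).
\]
If data have the variables $(\mathring\theta,\mathring\ell,\mathring q)$ relative to $n$, then the reversed data have the variables $(\mathring\theta,\mathring\ell,-\mathring q)$ relative to $-n$. The two have the same size $\cD$. Let $\varepsilon_\pm$ be the functions given by Theorem \ref{T:GLOBAL} for $\pm n$, and set $\varepsilon_* = \cI(\infty)^{-1/2}\min\{\varepsilon_+,\varepsilon_-\}$.

By Lemma \ref{L:HOPF}, smooth data with $\cD < \varepsilon_*$ have a unique smooth regular solution on each of the half-spaces $\{\pm t \geq 0\}$. The derivation of \eqref{E:FRAME} is valid for both signs of $t$. Since $M^0$ is invertible, this system expresses $\partial_t(\theta,\ell,q)$ as a smooth function of $(t,y)$, the unknowns, and their first $y$-derivatives. The two solutions thus have the same Taylor series at $t = 0$, and they join smoothly. Data with $\mathring\ell = 0$, $\mathring q = 0$, and small nonzero $\mathring\theta \in C_c^\infty$ prove the last claim of the theorem.

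Let $\mathscr D$ be the set of smooth data with $\mathring\rho > 0$ and $|\mathring v| < 1$ that satisfy $\cD < \varepsilon_*$ and $T^{00} < 2\mathsf e$ at every point. This is an open condition on the $4$-jet, and (2) holds by the above and by Theorem \ref{T:GLOBAL}(2).

To prove (1), we take $\mathring q = 0$. Then \eqref{E:TJ} gives
\[
T^{00}|_{t=0} = e^{(2+1/\kappa)\mathring\ell}\,\mathring\theta^{1/\kappa}g(\mathring\theta), \qquad g(\theta) = (1+K)(1 + \theta^2/4)^2 - K\theta^2 > 0.
\]
Given $\mathring\theta > 0$, we define $\mathring\ell$ by requiring that $T^{00}|_{t=0} = \mathsf e$. Then
\[
(2 + \kappa^{-1})\,\mathring\theta\,\partial_k\mathring\ell = \mathring\theta\,\partial_k\ln\mathsf e - \Big(\kappa^{-1} + \frac{\mathring\theta g'(\mathring\theta)}{g(\mathring\theta)}\Big)\partial_k\mathring\theta.
\]
Hence $\cD(y) \leq C(y)\sum_{|\alpha|\leq4}|\partial^\alpha\mathring\theta(y)|$ wherever the sum is at most $1$, with a continuous function $C(y)$ that depends only on $\mathsf e$ and $K$. Let $\{\psi_j\}_{j\geq1}$ be a locally finite partition of unity by compactly supported smooth functions. Choose $a_j > 0$ so small that
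\[
a_j\sum_{|\alpha|\leq4}|\partial^\alpha\psi_j| \leq 2^{-j-1}\min\{1,\varepsilon_*/C\}
\]
everywhere. Then $\mathring\theta = \sum_ja_j\psi_j$ is smooth and positive, and the resulting data belong to $\mathscr D$.

Finally, by \eqref{E:DEC}, the energy in $\cB(0,R)$ at a time $t_1$ is at most the energy in $\cB(0,R + |t_1 - t_2|)$ at any other time $t_2$. Letting $R \to \infty$ proves (3).
\end{proof}

\section{The Sharpness of the Condition $K > 1/5$}\label{S:SHARP}

In this section we use the rectangular coordinates $(t,x)$. The first lemma and the theorem involve no smallness assumption and no background field $n$.

\begin{definition}[\textbf{Compact bodies}]
A \emph{compact body} on $[0,T)$ is a regular solution on a relatively open set $\mathcal U \subset [0,T)\times\R^3$ such that, for each $T' \in [0,T)$, the set $\{h > 0,\ t \leq T'\}$ is nonempty and has compact closure in $\mathcal U$. We write $\Omega_t = \{x : h(t,x) > 0\}$.
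\end{definition}

The solutions of Theorem \ref{T:GLOBAL} with nonzero compactly supported $\mathring\theta$ are compact bodies. We extend $\rho$, $T^{\mu\nu}$, and $J$ by zero outside of $\mathcal U$. By Lemma \ref{L:CONS}, the energy $E$ and the particle number $\cN = \int J^0\,d^3x$ of a compact body are positive constants.

\begin{lemma}[\textbf{Confinement to a shell}]\label{L:SHELL}
Consider a compact body with $\Omega_0 \subset \cB(0,R)$ and $\mathring v \neq 0$ at every point of $\Omega_0$. Then $\Omega_t \subset \{x : ||x| - t| \leq R\}$ for $0 \leq t < T$.
\end{lemma}

\begin{proof}
The velocity $v$ is $C^1$ on $\mathcal U$, and $|v| \leq 1$. Along its flow lines, \eqref{E:REGH} is a linear homogeneous ordinary differential equation for $h$. A flow line that meets $\{h > 0\}$ therefore stays in this set. By the compactness assumption, it is defined on all of $[0,T)$. By continuous dependence, the flow lines that start on $\partial\Omega_0$ stay in the closure of $\{h > 0\}$, and so they too are defined on $[0,T)$.

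Let $\Psi_t$ be the flow map on $\overline\Omega_0$. It is continuous, it restricts to an orientation-preserving diffeomorphism from $\Omega_0$ onto $\Omega_t$, and it maps $\partial\Omega_0$ into $\{h = 0\}$. Hence $|x| \leq t + R$ on $\Omega_t$, and the Brouwer degree satisfies
\begin{equation}\label{E:DEGREE}
\deg(\Psi_t,\Omega_0,x) = 1 \qquad \text{for } x \in \Omega_t.
\end{equation}
By \eqref{E:REGV} and \eqref{E:REGC}, $V$ is constant and null along flow lines with $h = 0$. Thus
\[
\Psi_t(y) = y + t\mathring v(y), \qquad |\mathring v(y)| = 1, \qquad \text{for } y \in \partial\Omega_0.
\]

Suppose that $x \in \Omega_t$ and $|x| < t - R$. Then $|y - x| < t$ on $\partial\Omega_0$. The maps $y \mapsto s(y - x) + t\mathring v(y)$, $0 \leq s \leq 1$, therefore do not vanish on $\partial\Omega_0$. The degree is homotopy invariant and depends only on boundary values, so \eqref{E:DEGREE} gives $\deg(t\mathring v,\Omega_0,0) = 1$. Then $\mathring v$ has a zero in $\Omega_0$, which is a contradiction.
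\end{proof}

\begin{theorem}[\textbf{Breakdown for $K \leq 1/5$}]\label{T:SHARP}
Let $0 < K < 1$. Every compact body on $[0,T)$ with $\Omega_0 \subset \cB(0,R)$ and $\mathring v \neq 0$ at every point of $\Omega_0$ satisfies
\begin{equation}\label{E:UPPER}
\int_0^T\frac{dt}{(t+R)^{4\kappa}} \leq \frac{4R\,(8\pi R)^{2\kappa}}{1-K}\,\frac{E^{2+2\kappa}}{\cN^{2+4\kappa}}.
\end{equation}
Future-global compact bodies without an initial stagnation point exist if and only if $K > 1/5$.
\end{theorem}

\begin{proof}
Let $\mathcal V(t) = \int(t - |x|)T^{00}\,d^3x$. By Lemma \ref{L:SHELL}, $|\mathcal V| \leq RE$. The tensor $T^{\mu\nu}$ is continuous and compactly supported in space, so we may test the energy equation with the Lipschitz function $t - |x|$. Using \eqref{E:DEC}, we obtain
\[
\mathcal V(t) - \mathcal V(0) = \int_0^t\!\!\int\Big(T^{00} - \frac{x_i}{|x|}T^{0i}\Big)\,d^3x\,ds \geq \frac{1-K}{2}\int_0^t\!\!\int\rho\,d^3x\,ds.
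\]
Therefore
\begin{equation}\label{E:MORAWETZ}
\int_0^T\!\!\int\rho\,d^3x\,dt \leq \frac{4RE}{1-K}.
\end{equation}

On $\Omega_t$, \eqref{E:DEC} also gives $J^0 = \rho^{1/(1+K)}u^0 \leq (T^{00})^{1/2}\rho^{1/(2+4\kappa)}$. We apply H\"older's inequality with
\[
\frac12 + \frac{1}{2+4\kappa} + \frac{\kappa}{1+2\kappa} = 1
\]
and raise the result to the power $2 + 4\kappa$. This yields
\[
\cN^{2+4\kappa} \leq E^{1+2\kappa}\,|\Omega_t|^{2\kappa}\int\rho\,d^3x.
\]
By Lemma \ref{L:SHELL}, $|\Omega_t| \leq 8\pi R(t+R)^2$. Together with \eqref{E:MORAWETZ}, this proves \eqref{E:UPPER}.

If $K \leq 1/5$, then $4\kappa \leq 1$, and \eqref{E:UPPER} forces $T < \infty$. If $K > 1/5$, then we apply Theorem \ref{T:GLOBAL} with $T = \infty$, $\mathring\ell = 0$, $\mathring q = 0$, and small nonzero $\mathring\theta \in C_c^\infty(\cO)$. By \eqref{E:D}, the initial velocity is
\begin{equation}\label{E:V0}
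\mathring v = \frac{4 - \mathring\theta^2}{4 + \mathring\theta^2}\,n,
\end{equation}
which does not vanish.
\end{proof}

\begin{corollary}[\textbf{The lifespan}]\label{C:LIFESPAN}
Let $n$ satisfy \textbf{A1}--\textbf{A2}. Fix a smooth function $\mathring\ell$ on $\cO$ and a nonzero function $f \in C_c^\infty(\cO)$ with $f \geq 0$. Let $T_\epsilon$ be the supremum of the times $T$ such that there is a compact body on $[0,T)$ with the data $(\mathring\theta,\mathring\ell,\mathring q) = (\epsilon f,\mathring\ell,0)$. Then for all small $\epsilon > 0$, with constants independent of $\epsilon$,
\[
\begin{cases}
T_\epsilon = \infty, & 1/5 < K < 1,\\
\ln T_\epsilon \approx \epsilon^{-2}, & K = 1/5,\\
T_\epsilon \approx \epsilon^{-2(1-K)/(1-5K)}, & 0 < K < 1/5.
\end{cases}
\]
\end{corollary}

\begin{proof}
We have $\cD \lesssim \epsilon$, and $\cD = 0$ outside of the support of $f$. Hence \eqref{E:SMALL} holds whenever $\epsilon^2\cI(T)$ is less than a fixed positive constant. This proves the claim for $K > 1/5$. For $K \leq 1/5$, it shows that $\cI(T_\epsilon) \gtrsim \epsilon^{-2}$.

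By \eqref{E:V0}, Theorem \ref{T:SHARP} applies to these data. By \eqref{E:TJ}, $E \approx \cN \approx \epsilon^{1/\kappa}$, so the right-hand side of \eqref{E:UPPER} is $\approx \epsilon^{-2}$. When $K \leq 1/5$ we have $2\sigma = 4\kappa$, and we conclude that $\cI(T_\epsilon) \approx \epsilon^{-2}$. It remains to evaluate the integral in \eqref{E:TAU}, using $1 - 4\kappa = (1-5K)/(1-K)$.
\end{proof}

\appendix
\section{Local Existence and Sobolev--Moser Inequalities}

We record the standard results that we have used. The first follows from the local existence theorem for symmetric hyperbolic systems; see \cite{Kat} or \cite[Chapter 16]{Tay}. To apply that theorem, one subtracts a smooth extension of the data and cuts off the system outside of a slightly larger ball.

\begin{proposition}\label{P:LOCAL}
Let $W_1$ be smooth on a closed ball $\overline{\cB} \subset \R^3$. Let $\mathsf A^\nu(t,y,W)$ and $\mathsf F(t,y,W)$ be smooth near $\{(t_1,y,W_1(y)) : y \in \overline{\cB}\}$, with $\mathsf A^\nu$ symmetric and $\mathsf A^0$ positive definite. Then for some $s > 0$, the system $\mathsf A^\nu\partial_\nu W = \mathsf F$ has a smooth solution on $[t_1,t_1+s]\times\overline{\cB}$ with $W(t_1) = W_1$.
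\end{proposition}

The next estimates follow from their counterparts on $\R^3$ \cite[Chapter 13]{Tay} by means of an extension operator.

\begin{proposition}\label{P:MOSER}
Let $N \geq 3$ and $|\alpha| \leq N$. On balls in $\R^3$ with radii in $[r,2r]$, and with constants that depend only on $r$ and $N$, we have $\|f\|_{C^1} \lesssim \|f\|_{H^N}$ and
\begin{gather*}
\|fg\|_{H^N} \lesssim \|f\|_{L^\infty}\|g\|_{H^N} + \|f\|_{H^N}\|g\|_{L^\infty},\\
\|\partial^\alpha(f\partial_ig) - f\partial^\alpha\partial_ig\|_{L^2} \lesssim \|f\|_{C^1}\|g\|_{H^N} + \|f\|_{H^N}\|g\|_{C^1}.
\end{gather*}
If $\mathsf G(y,\tau,U)$ is smooth and $(y,\tau,U(y))$ stays in a fixed compact convex subset of its domain, then $\|\mathsf G(\cdot,\tau,U)\|_{H^N} \leq C(1 + \|U\|_{H^N})$. Here $C$ also depends on $\mathsf G$ and on that subset.
\end{proposition}

\end{document}
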